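\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}
\title{The hard edge of biorthogonal ensembles\\ in a general external field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n$ particles on $[0,+\infty)$ with pair interaction $|(x-y)(x^\theta-y^\theta)|^{\beta/2}$, where $\theta,\beta>0$, in a continuous external field $V$ satisfying a Dini condition at $0$. We show that the equilibrium mass of $[0,x]$ is $(c_V+o(1))x^{\theta/(1+\theta)}$ as $x\to0$, and that the law of the smallest particles depends asymptotically on $V$ only through $c_V$. For $\beta=2$ and $c_V>0$, the correlation kernel converges to Borodin's kernel, as predicted by Claeys and Romano. No analyticity, differentiability or one-cut assumption is needed, and the Dini condition is necessary if $V$ is nondecreasing.
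\end{abstract}

\section{Introduction}

Fix $\theta>0$, $\beta>0$ and $\alpha>-1$. This paper is about the smallest of $n$ particles $0<\lambda_1<\dots<\lambda_n$ with joint density
\begin{equation}\label{model}
\frac1{Z_n}\prod_{i<j}\big[(\lambda_j-\lambda_i)(\lambda_j^\theta-\lambda_i^\theta)\big]^{\beta/2}\prod_{j=1}^n\lambda_j^\alpha e^{-\frac\beta2nV(\lambda_j)}.
\end{equation}
Throughout, $V:[0,+\infty)\to\mathbb R$ is continuous and $V(x)/\log x\to+\infty$ as $x\to+\infty$. For $\theta=1$, (\ref{model}) is a $\beta$-ensemble with a hard edge. For $\beta=2$ it is the Muttalib--Borodin ensemble \cite{Mu,Bo}, a determinantal process with kernel
\[
K_n(x,y)=\sqrt{w(x)w(y)}\sum_{j=0}^{n-1}p_j(x)q_j(y^\theta),\qquad w(x)=x^\alpha e^{-nV(x)},
\]
where $p_j,q_j$ are polynomials of degree $j$ such that $\int_0^\infty p_j(x)q_k(x^\theta)w(x)dx=\delta_{jk}$. We write
\[
\gamma=\frac{\theta}{1+\theta},\qquad \kappa(x,y)=\log|x-y|+\log|x^\theta-y^\theta|,\qquad U^\mu(x)=\int\kappa(x,y)d\mu(y).
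\]
The equilibrium measure $\mu_V$ is the probability measure on $[0,+\infty)$ which minimizes $I(\mu)=\int(V-\frac12U^\mu)d\mu$. It describes the particles on the macroscopic scale.

For $\beta=2$ and $V(x)=x$, Borodin \cite{Bo} found that
\begin{multline}\label{Borodin}
\lim_{n\to\infty}n^{-1/\gamma}K_n\big(xn^{-1/\gamma},yn^{-1/\gamma}\big)=\mathbb K_{\alpha,\theta}(x,y)\\
:=\theta(xy)^{\alpha/2}\int_0^1J_{\frac{\alpha+1}\theta,\frac1\theta}(xt)\,J_{\alpha+1,\theta}\big((yt)^\theta\big)t^\alpha dt,
\end{multline}
where $J_{a,a'}(x)=\sum_{j\ge0}(-x)^j/(j!\,\Gamma(a+ja'))$. Claeys and Romano \cite[Theorem 1.8 and Remark 1.9]{CR} considered $\theta>1$ and $V\in C^2$ with $xV''+V'>0$ and $V''\ge0$. They proved that $\mu_V$ then lives on one interval starting at $0$, with an explicit density which behaves like $d_1x^{-1/(1+\theta)}$, $d_1>0$. They also predicted that (\ref{Borodin}) holds, after rescaling, for every one-cut field with $d_1\ne0$ \cite[Section 5]{CR}.

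It was later seen that $V''\geq 0$ and $\theta>1$ can be dropped from their theorem; see \cite{KM,Mo} and \cite[Section 1.3]{Wa}. The prediction was confirmed for real analytic, one-cut regular fields by Riemann--Hilbert methods. This was done for $\theta=1/2$ by Kuijlaars and Molag \cite{KM}, for $1/\theta\in\mathbb N$ by Molag \cite{Mo}, for $\theta\in\mathbb N$ by Wang and Zhang \cite{WZ}, and for all $\theta>0$ by Wang \cite{Wa}, whose kernel limit is stated under the condition $xV''+V'>0$. It is remarked in \cite{KM,Mo} that the one-cut assumption is not essential for their values of $\theta$. For general $\beta$, the results we know of concern $\theta=1$. Ram\'irez and Rider \cite{RR} obtained the limit for $V(x)=x$. Rider and Waters \cite{RW} proved its universality for $\beta\ge1$ and polynomial $V$ with $V(x^2)$ uniformly convex.

\medskip

We replace all these hypotheses by one condition at the origin:
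\begin{equation}\label{Dini}
\int_0^1\frac{\omega(x)}{x^{1+\gamma}}dx<\infty,\qquad \omega(x)=\max_{0\le y\le x}|V(y)-V(0)|.
\end{equation}
It holds, for instance, if $V(x)-V(0)=O(x^{\gamma+\varepsilon})$ for some $\varepsilon>0$. Our first result extends the hard edge behavior found in \cite{CR} to this class, whatever the shape of the support.

\begin{theorem}\label{thm:eq}
Let $\theta>0$ and let $V$ satisfy (\ref{Dini}).
\begin{itemize}
\item[(a)] The limit $c_V=\lim_{x\to0}x^{-\gamma}\mu_V([0,x])$ exists. It is given by the absolutely convergent integral
\begin{equation}\label{cV}
c_V=\frac{\gamma\sin^2\pi\gamma}{\pi^2}\int_0^\infty\frac{U^{\mu_V}(t)-U^{\mu_V}(0)}{t^{1+\gamma}}dt.
\end{equation}
\item[(b)] If $V(x)\ge V(0)$ for all $x$, then $c_V>0$.
\item[(c)] There is $s_*\in[0,+\infty]$ such that $c_{sV}>0$ for $0<s<s_*$, and $0\notin\supp\mu_{sV}$ for $s>s_*$.
\item[(d)] If $c_V>0$ and $V$ is $C^2$ near $0$, then $\mu_V$ has a continuous density $\psi$ on some interval $(0,\varepsilon)$, and $\psi(x)=\gamma c_Vx^{-1/(1+\theta)}(1+o(1))$ as $x\to0$.
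\end{itemize}
\end{theorem}

\begin{remark}
The condition $xV''+V'>0$ of \cite{CR} makes $V$ increasing, so it is a special case of (b). By (c), a field whose support reaches $0$ has $c_V>0$, except for at most one field on each ray $\{sV:s>0\}$. This is an analogue, at the hard edge, of the generic regularity of \cite{KMc}.
\end{remark}

The main result is that $c_V$ is the only feature of $V$ seen by the smallest particles.

\begin{theorem}\label{thm:univ}
For all $\theta,\beta>0$ and $\alpha>-1$ there is a random increasing sequence $(\zeta_j)_{j\ge1}$ in $(0,+\infty)$, whose law depends only on $\alpha,\beta,\theta$, such that the following holds for every $V$ satisfying (\ref{Dini}).
\begin{itemize}
\item[(a)] If $c_V>0$, the finite-dimensional distributions of $\big((c_Vn)^{1/\gamma}\lambda_j\big)_{j\ge1}$ converge to those of $(\zeta_j)_{j\ge1}$. All correlation functions converge too, locally uniformly in $(0,+\infty)^k$.
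\item[(b)] If $c_V=0$, then $n^{1/\gamma}\lambda_1\to+\infty$ in probability.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:kernel}
Let $\beta=2$, $\theta>0$, $\alpha>-1$, and let $V$ satisfy (\ref{Dini}) with $c_V>0$. Put $c_*=\frac1\pi(1+\theta)\theta^{-\gamma}\sin\pi\gamma$ and $r_n=(c_Vn/c_*)^{1/\gamma}$. Then, locally uniformly for $x,y>0$,
\[
\lim_{n\to\infty}\frac1{r_n}K_n\Big(\frac x{r_n},\frac y{r_n}\Big)=\mathbb K_{\alpha,\theta}(x,y).
\]
\end{theorem}

This proves the prediction of \cite{CR} in full, and without the one-cut assumption. For $\theta=1$, the sequence $(\zeta_j)$ is a multiple of the process of \cite{RR}, so Theorem \ref{thm:univ} also extends \cite{RW} to all $\beta>0$ and all fields satisfying (\ref{Dini}). The hypothesis cannot be weakened for monotone fields:

\begin{theorem}\label{thm:sharp}
If $V$ is nondecreasing and (\ref{Dini}) fails, then $\limsup_{x\to0}x^{-\gamma}\mu_V([0,x])=+\infty$, and $n^{1/\gamma}\lambda_1\to0$ in probability.
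\end{theorem}

\begin{remark}
Our method gives no rate of convergence, whereas \cite{Wa} has rates for the polynomials. We do not treat the bulk or the soft edges. Nor do we treat the finer scale at the transition from a hard to a soft edge, for which see \cite{WX} when $\theta\in\mathbb N$.
\end{remark}

The proofs use no Riemann--Hilbert analysis. The interaction in (\ref{model}) is totally positive and homogeneous. Hence, if all particles beyond the $K$th are known up to a factor $1\pm\varepsilon$, the law of the first $K$ is known up to the same factor. So we only need a law of large numbers, valid down to the microscopic scale.

Conditioning on distant particles is a well-known route to universality \cite{BEY}, and Molag and Stevens \cite{MS} studied the hard edge with frozen particles for $\theta=1$, $\beta=2$. The monotonicity rests on the Holley--Preston inequality \cite{Pr,KR}. Lemma \ref{lem:one} treats a typical configuration as an approximate Fekete set, an idea used for planar Coulomb gases by Ameur and Romero \cite{AR}.

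\subsubsection*{Outline}
Section \ref{sec:eq} contains a Poisson formula for $\kappa$ and the proof of Theorem \ref{thm:eq}. In Section \ref{sec:meso} we apply that formula to the particles themselves, and locate them between the microscopic and the macroscopic scale. Theorems \ref{thm:univ}, \ref{thm:kernel} and \ref{thm:sharp} are proved in Section \ref{sec:limit}.

\section{Equilibrium problem}\label{sec:eq}

From now on $V(0)=0$, $b=\beta/2$ and $m=\min(1,\theta)$. Note that $m>\gamma$. We use the following elementary facts.
\begin{itemize}
\item $\kappa(x,y)=(1+\theta)\log y+\kappa(x/y,1)\le(1+\theta)\log\max(x,y)$.
\item $\kappa(t,1)=O(t^m)$ as $t\to0$.
\item $\kappa(\cdot,y)$ decreases on $[0,y)$, increases on $(y,+\infty)$, and is a concave function of $\log x$ on both intervals.
\end{itemize}
The measure $\mu=\mu_V$ is unique and compactly supported. It is characterized by the existence of a constant $\ell$ with
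\begin{equation}\label{EL}
U^\mu\le V+\ell\quad\text{on }[0,+\infty),\qquad U^\mu=V+\ell\quad\text{on }\supp\mu;
\end{equation}
see \cite{BLTW}. There is no exceptional set here, because $U^\mu(x)$ is at most the lower limit of the averages of $U^\mu$ over $[x,x+r]$ as $r\to0$. The two logarithmic potentials in $U^\mu$ are upper semicontinuous and their sum is continuous on the support. So each is continuous there, and $U^\mu$ is continuous everywhere by the continuity principle \cite{ST}.

\subsection{A Poisson formula}

Let $p=\gamma\sin(\pi\gamma)/\pi$, $A=\pi\gamma/\sin\pi\gamma$, and
\[
P(t)=\frac{p\,t^\gamma}{1-2t^\gamma\cos\pi\gamma+t^{2\gamma}},\qquad Q(t)=-tP'(t).
\]
Then $P>0$, and both $P$ and $|Q|$ are at most $C\min(t^\gamma,t^{-\gamma})$. As $t\to\infty$,
\begin{equation}\label{PQ}
P(t)=pt^{-\gamma}+O(t^{-2\gamma}),\qquad Q(t)=\gamma pt^{-\gamma}+O(t^{-2\gamma}).
\end{equation}
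The function $P$ comes from the Poisson kernel of a sector of opening $\pi+\pi/\theta$, made of the upper halves of the two domains which are glued together in \cite{CR}.

\begin{lemma}\label{lem:poisson}
We have $\int_0^\infty P\,\frac{dt}t=\frac1{1+\theta}$ and $\int_0^\infty Q\,\frac{dt}t=0$. For $x,y>0$,
\[
\log(x+y)=\int_0^\infty\kappa(t,y)P\Big(\frac tx\Big)\frac{dt}t,\qquad \frac x{x+y}=\int_0^\infty\kappa(t,y)Q\Big(\frac tx\Big)\frac{dt}t.
\]
\end{lemma}

\begin{proof}
For $0<\operatorname{Re}s<\gamma$, classical Mellin integrals give
\[
\int_0^\infty\frac{\kappa(t,1)}{t^{1+s}}dt=\frac\pi s\Big(\cot\pi s+\cot\frac{\pi s}\theta\Big),\qquad \int_0^\infty P(t)t^{s-1}dt=\frac{\sin(\pi s/\theta)}{\sin(\pi s/\gamma)}.
\]
Letting $s\to0$ gives the integral of $P$. Since $1+1/\theta=1/\gamma$, the product of the two expressions is $\pi/(s\sin\pi s)=\int_0^\infty\log(1+x)x^{-1-s}dx$. This proves the first identity for $y=1$, and the general case follows by scaling. The statements on $Q$ follow by applying $x\partial_x$.
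\end{proof}

For a measure $\nu$ on $[0,+\infty)$, let $F_\nu(x)=\int\frac x{x+y}d\nu(y)$. Then $\nu([0,x])\le2F_\nu(x)$. We need the classical Tauberian theorem in the following form.

\begin{lemma}\label{lem:taub}
For every $\varepsilon>0$ there is $\eta>0$ such that, for all $\nu$ and $r>0$, the bound $|x^{-\gamma}F_\nu(x)-A|\le\eta$ on $[\eta r,r/\eta]$ implies $|r^{-\gamma}\nu([0,r])-1|\le\varepsilon$.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. It suffices to show that $\nu_i([0,1])\to1$ whenever $F_{\nu_i}(x)\to Ax^\gamma$ for all $x>0$. Now $Ax^\gamma=F_\nu(x)$ for $d\nu=d(y^\gamma)$, and the functions $y\mapsto x(1+y)/(x+y)$ span a dense subspace of $C[0,+\infty]$. So $\nu_i/(1+y)\to\nu/(1+y)$ weakly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eq}}

Let $\mu=\mu_V$ and $u=U^\mu-U^\mu(0)$. By Lemma \ref{lem:poisson},
\begin{equation}\label{uP}
\int\log\Big(1+\frac xy\Big)d\mu(y)=\int_0^\infty u(t)P\Big(\frac tx\Big)\frac{dt}t,\qquad F_\mu(x)=\int_0^\infty u(t)Q\Big(\frac tx\Big)\frac{dt}t.
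\end{equation}

\paragraph{Part (a).}
If $0\in\supp\mu$, then $u\le V$ by (\ref{EL}). Otherwise $u(t)=O(t^m)$ at $0$. At infinity, $u(t)=O(\log t)$. Hence $u_+(t)t^{-1-\gamma}$ is integrable, and this is our only use of (\ref{Dini}).

Divide the first identity in (\ref{uP}) by $x^\gamma$ and let $x\to0$. The left side is nonnegative, so by (\ref{PQ}) and Fatou's lemma $u_-(t)t^{-1-\gamma}$ is integrable too. Dominated convergence in the second identity gives
\begin{equation}\label{Flim}
\lim_{x\to0}x^{-\gamma}F_\mu(x)=\gamma p\int_0^\infty u(t)t^{-1-\gamma}dt=Ac,
\end{equation}
where $c$ is the right side of (\ref{cV}). If $c>0$, we apply Lemma \ref{lem:taub} to $\mu/c$. If $c=0$, we use $\mu([0,x])\le2F_\mu(x)$.

\paragraph{Part (b).}
Let $V\ge0$. Then $U^\mu\ge\ell$ on $\supp\mu$. The function $U^\mu$ decreases to the left of the support, increases to its right, and is concave in $\log x$ on each gap. So $U^\mu\ge\ell$ everywhere. As $U^\mu(0)\le\ell$, we have shown, without using (\ref{Dini}), that
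\begin{equation}\label{pos}
V\ge V(0)=0\quad\Longrightarrow\quad U^{\mu_V}\ge\ell=U^{\mu_V}(0).
\end{equation}
Thus $u\ge0$. Since $u(t)\to+\infty$, (\ref{cV}) is positive.

\paragraph{Part (c).}
It suffices to prove that $0\in\supp\mu_V$ implies $c_{sV}>0$ for $0<s<1$; then $s_*=\sup\{s:0\in\supp\mu_{sV}\}$, with $\sup\emptyset=0$, has the stated property. We decompose $\mu_{sV}$ in the spirit of \cite{BR}.

The field $W=\frac s{1-s}(V+\ell-U^\mu)$ is continuous, nonnegative and satisfies the growth condition. It vanishes on $\supp\mu$, and so at $0$. Let $\sigma=\mu_W$, with constant $\ell'$. By (\ref{EL}) and (\ref{pos}), $\ell'\le U^\sigma\le W+\ell'$. Therefore $U^\sigma=W+\ell'$ on $\supp\mu$ as well as on $\supp\sigma$. The measure $\nu=s\mu+(1-s)\sigma$ thus satisfies
\[
U^\nu\le sV+s\ell+(1-s)\ell',
\]
with equality on its support. So $\nu=\mu_{sV}$. In formula (\ref{cV}) for $c_{sV}$, the measure $\mu$ contributes $sc_V\ge0$, and $\sigma$ contributes a positive amount by (\ref{pos}).

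\paragraph{Part (d).}
Let $D=t\,d/dt$. If $t$ is small and lies in a gap of the support, then
\[
D^2U^\mu(t)\le-\int\frac{ty}{(t-y)^2}d\mu(y)\le-2\mu([t/2,t])\le-c't^\gamma
\]
with $c'>0$, while $D^2V=O(t)$. On a gap close to $0$, the function $U^\mu-V-\ell$ would then be strictly concave in $\log t$ and zero at both ends, which contradicts (\ref{EL}). So the support contains an interval $[0,2\varepsilon]$, on which $u=V$ is $C^2$.

Write $u=u_1+u_2$, where $u_1=\chi u$ and $\chi$ is smooth, supported in $[0,2\varepsilon)$ and equal to $1$ on $[0,\varepsilon]$. The second identity in (\ref{uP}) continues analytically to $|\arg z|<\pi$. The contribution of $u_2$ is a convergent power series in $z^\gamma$ for $|z|<\varepsilon$, with no constant term. For $u_1$ we note that $Q=D^2S$, where
\[
S(t)=\frac1{2\pi i}\Big[\log(1-e^{-i\pi\gamma}t^{-\gamma})-\log(1-e^{i\pi\gamma}t^{-\gamma})\Big].
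\]
Two integrations by parts turn its contribution into $\int_0^{2\varepsilon}D^2u_1(t)S(t/z)\frac{dt}t$, and $D^2u_1=O(t)$. Uniformly for $|\arg z|\le\pi$,
\[
S(t/z)=\begin{cases}O\big(1+\big|\log|1-|z|/t|\big|\big),&t\le2|z|,\\ \frac p\gamma(z/t)^\gamma+O\big(|z/t|^{2\gamma}\big),&t\ge2|z|.\end{cases}
\]
Hence $F_\mu$ has continuous boundary values on $(-\varepsilon,0)$, and $F_\mu(z)=\mathrm{const}\cdot z^\gamma+o(|z|^\gamma)$ uniformly in $\arg z$. The constant is $Ac_V$ by (\ref{Flim}). Stieltjes inversion gives
\[
\pi x\psi(x)=\operatorname{Im}F_\mu(xe^{i\pi})=\pi\gamma c_Vx^\gamma(1+o(1)).\qquad\Box
\]

\subsection{The Laguerre case}\label{sec:lag}

For $V(x)=x$ and any $\theta>0$, the image of $\mu_V$ under $x\mapsto(x/\theta)^\theta$ is the Fuss--Catalan law \cite[Proposition 1.3]{FW}. Its density behaves like $\frac1\pi\sin(\pi\gamma)s^{-\gamma}$ as $s\to0$. So $c_V$ equals the constant $c_*$ of Theorem \ref{thm:kernel}. For $\theta>1$ this can also be read off from \cite[Section 4.5.1]{CR}.

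\section{The particles at intermediate scales}\label{sec:meso}

In order to treat correlation functions later, we fix $k\ge0$ and keep only $n-k$ particles in (\ref{model}), still with the weight $\lambda^\alpha e^{-bnV(\lambda)}$. The next lemma is standard; see \cite{BLTW,Bu} for $\beta=2$.

\begin{lemma}\label{lem:lln}
The empirical measure of the $\lambda_j$ converges weakly to $\mu_V$, in probability.
\end{lemma}

\begin{proof}
Let $\Phi(x,y)=\frac12(V(x)+V(y)-\kappa(x,y))$, so that $I(\nu)=\iint\Phi\,d\nu d\nu$. Let $\rho$ be the probability measure proportional to $x^\alpha e^{-b(k+1)V}dx$. The unordered particles have density $Z^{-1}\exp(-b\sum_{i\ne j}\Phi(\lambda_i,\lambda_j))$ with respect to $\rho^{\otimes(n-k)}$. By Jensen's inequality, $\log Z\ge-bn^2I(\nu)-O(n)$ for every compactly supported $\nu$ with bounded density with respect to $\rho$.

We can make $I(\nu)$ arbitrarily close to $I(\mu_V)$: restrict $\mu_V$ to $[\varepsilon,+\infty)$, normalize, average over dilations by factors in $[1,1+\varepsilon]$, and use the convexity of $I$. On the other hand, $\Phi$ has compact sublevel sets. So on a closed set of measures not containing $\mu_V$, the infimum of $\iint\min(\Phi,M)\,d\nu d\nu$ exceeds $I(\mu_V)$ for $M$ large. Such a set therefore has probability $O(e^{-c'n^2})$ with $c'>0$.
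\end{proof}

For the rest of this section we assume (\ref{Dini}). Let $T=(c_Vn)^{1/\gamma}$ if $c_V>0$, and $T=n^{1/\gamma}$ if $c_V=0$. Put
\[
\xi_j=T\lambda_j,\qquad v(t)=nV(t/T),\qquad N(x)=\#\{j:\xi_j\le x\},
\]
\[
U(t)=\sum_j\kappa(t,\xi_j),\qquad U_i(t)=U(t)-\kappa(t,\xi_i).
\]
A \emph{scale} is a number $R=2^lT\ge2$ with $l\in\mathbb Z$. Sums over $R$ run over scales, and $\delta,\delta_1,\delta_2$ denote negative powers of $2$. Constants $C$ depend only on $\alpha,\beta,\theta,c_V$. By (\ref{Dini}),
\begin{equation}\label{Omega}
\sum_{R\le\delta T}R^{-\gamma}n\,\omega(R/T)\le C\Omega(\delta),\qquad \Omega(\delta):=\int_0^{2\delta}\frac{\omega(r)}{r^{1+\gamma}}dr\to0\quad(\delta\to0).
\end{equation}
Also $\omega(r)=o(r^\gamma)$, so $v\to0$ locally uniformly as $n\to\infty$.

Let $\tau_R$ be the probability measure $d(t/R)^\gamma$ on $[0,R]$. By scaling to $R=1$, one checks that
\begin{equation}\label{tail}
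\tau_R\{t:(1+\theta)\log R-\kappa(t,y)>s\}\le Ce^{-s/C},\qquad 0\le y\le R,\ s\ge0.
\end{equation}

\subsection{The potential is almost constant}

Set $e_R=n\,\omega(R/T)+\log R+\log(1+N(R))$.

\begin{lemma}\label{lem:one}
For $R_0\ge2$ there is an event $\mathcal G(R_0)$ of probability at least $1-2/R_0$ on which, for every scale $R\ge R_0$, there is a number $L_R$ such that
\begin{itemize}
\item[(i)] $\int(U-L_R)_+d\tau_R\le C$,
\item[(ii)] $U_i(\xi_i)\ge L_R-Ce_R$ whenever $\xi_i\le R$,
\item[(iii)] $\int_0^{\xi_{N(R)}}|U-L_R|\,d\tau_R\le Ce_R$ if $N(R)\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi_R$ be the probability measure on $[0,R]$ proportional to $t^\alpha dt$, and define $L_R$ by $e^{bL_R}=\int e^{bU}d\pi_R$. Then (i) follows by integrating
\[
b(U-L_R)_+\le e^{b(U-L_R)}\frac{d\pi_R}{d\tau_R}+\log_+\frac{d\tau_R}{d\pi_R}.
\]

For (ii), label the particles at random. Condition on $\xi_i\le R$ and on all other particles; this determines $N(R)$. Then $\xi_i$ has density $g_i=e^{b(U_i-v)}/\int e^{b(U_i-v)}d\pi_R$ with respect to $\pi_R$. So the conditional probability that $g_i(\xi_i)<1/(RN(R))$ is at most $1/(RN(R))$. The probability that this happens for some $\xi_i\le R$ is therefore at most
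\[
\sum_i\EE\Big[\frac{1_{\{\xi_i\le R\}}}{RN(R)}\Big]\le\frac1R.
\]
Let $\mathcal G(R_0)$ be the event that it happens for no scale $R\ge R_0$. On $[0,R]$ we have $|v|\le n\,\omega(R/T)$ and $U_i\ge U-(1+\theta)\log R$. Thus $g_i(\xi_i)\ge1/(RN(R))$ gives (ii).

For (iii), order the particles again and let $h(t)=\max_{\xi_i\le R}[(1+\theta)\log R-\kappa(t,\xi_i)]$. By (\ref{tail}) and a union bound, $\int h\,d\tau_R\le Ce_R$. Suppose that $\xi_i<t<\xi_{i+1}\le R$. The function $U-\kappa(\cdot,\xi_i)-\kappa(\cdot,\xi_{i+1})$ is concave in $\log t$ on $[\xi_i,\xi_{i+1}]$. By (ii) and $\kappa(\xi_i,\xi_{i+1})\le(1+\theta)\log R$, it is at least $L_R-Ce_R$ at both ends. Hence
\[
U(t)\ge L_R-Ce_R-2h(t).
\]
The same bound holds for $t<\xi_1$, since there $U_1(t)\ge U_1(\xi_1)$. Together with (i), this gives (iii).
\end{proof}

Now define
\[
F(x)=\sum_j\frac x{x+\xi_j},\quad H(x)=x^{-\gamma}F(x),\quad \overline U_R=\int U\,d\tau_R,\quad \osc(R)=\int|U-\overline U_R|\,d\tau_R.
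\]
By (\ref{tail}), and by monotonicity in $y$ when $y>R$, we have $\int|\kappa(t,y)-(1+\theta)\log\max(R,y)|\,d\tau_R(t)\le C$ for all $y$. So $\osc(R)\le Cn$ always holds.

\begin{lemma}\label{lem:var}
For scales $x_0\le x_1$ and $x_0/2\le x\le x_1$,
\[
|H(x)-H(x_1)|\le C\sum_{R\ge x_0}\min\big(1,(x_1/R)^\gamma\big)R^{-\gamma}\osc(R).
\]
\end{lemma}

\begin{proof}
Let $y$ be a scale and $y/2\le y'\le y$. By Lemma \ref{lem:poisson},
\[
H(y)-H(y')=\int_0^\infty(U(t)-\overline U_y)E(t)\frac{dt}t,\qquad E(t)=y^{-\gamma}Q(t/y)-y'^{-\gamma}Q(t/y').
\]
The leading terms in (\ref{PQ}) cancel, so $|E(t)|\le Cy^{-\gamma}\min((t/y)^\gamma,(y/t)^{2\gamma})$. Since $|\overline U_R-\overline U_{R/2}|\le2^\gamma\osc(R)$, we have $\int|U-\overline U_y|\,d\tau_{2^iy}\le C\sum_{l=0}^i\osc(2^ly)$. Splitting the integral at the points $2^iy$, we obtain
\[
|H(y)-H(y')|\le Cy^{-\gamma}\sum_{l\ge0}2^{-2\gamma l}\osc(2^ly)=C\sum_{R\ge y}(y/R)^\gamma R^{-\gamma}\osc(R).
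\]
Now sum over the scales $y\in[x_0,x_1]$.
\end{proof}

\subsection{The case $c_V>0$}

\begin{proposition}\label{prop:pos}
Let $c_V>0$ and $\varepsilon>0$. There are $K_0$ and $\delta>0$ such that, for large $n$, with probability at least $1-\varepsilon$,
\[
(1-\varepsilon)j^{1/\gamma}\le\xi_j\le(1+\varepsilon)j^{1/\gamma}\qquad\text{for all }K_0\le j\le\delta n.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:taub} applied to $\sum_j\delta_{\xi_j}$, it suffices to prove the following. Given $0<\eta\le A/4$, there are $R_0$ and $\delta$ such that, for large $n$, with probability at least $1-\varepsilon$,
\begin{equation}\label{Hbound}
|H(x)-A|\le2\eta\qquad\text{for }R_0\le x\le\delta T.
\end{equation}

By Lemma \ref{lem:lln}, $H(rT)\to c_V^{-1}r^{-\gamma}F_{\mu_V}(r)$ in probability. The convergence is locally uniform in $r>0$, because $F$ is monotone. By (\ref{Flim}), if $\delta$ is small, then with probability tending to $1$
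\begin{equation}\label{top}
|H-A|\le\eta\quad\text{on }[\delta^3T,\delta T].
\end{equation}
We work on the intersection of this event with $\mathcal G(R_0)$, where $R_0\ge4/\varepsilon$, and use downward induction. Let $x_0\in[R_0,\delta^3T]$ be a scale such that $|H-A|\le2\eta$ on $[x_0,\delta T]$. We show that the bound extends to $[x_0/2,x_0]$.

Since $\gamma<1$, we can fix a power $M$ of $2$ with $M^{\gamma/2}>8(1+M^{\gamma-1/2})$. Let $R\in[x_0,\delta T/M]$ be a scale. Then $(R,MR]$ contains a particle. For otherwise
\[
\frac A2M^{\gamma/2}R^\gamma\le F(\sqrt MR)\le2F(R)+2M^{-1/2}F(MR)\le4A(1+M^{\gamma-1/2})R^\gamma,
\]
contrary to the choice of $M$. Moreover $N(MR)\le2F(MR)\le4A(MR)^\gamma$. Lemma \ref{lem:one}(iii) at scale $MR$ now gives
\[
\osc(R)\le2M^\gamma\int_0^R|U-L_{MR}|\,d\tau_{MR}\le C\big(n\,\omega(MR/T)+\log R\big).
\]
We insert this in Lemma \ref{lem:var} with $x_1=\delta^3T$, and use $\osc(R)\le Cn$ for $R>\delta T/M$. By (\ref{Omega}), for $x\in[x_0/2,x_0]$,
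\[
|H(x)-H(x_1)|\le C\Big(\Omega(\delta)+R_0^{-\gamma}\log R_0+\frac{n\,x_1^\gamma}{(\delta T)^{2\gamma}}\Big)\le C\big(\Omega(\delta)+R_0^{-\gamma}\log R_0+\delta^\gamma\big).
\]
The constant does not depend on $x_0$, $\delta$ or $R_0$. So the right side is at most $\eta$ if $\delta$ is small and $R_0$ is large. With (\ref{top}), this completes the induction and proves (\ref{Hbound}).
\end{proof}

\subsection{The case $c_V=0$}

\begin{proposition}\label{prop:zero}
Let $c_V=0$, $\varepsilon,z>0$ and $a\ge1$. There are $K_0$ and $\delta>0$ such that, for large $n$, with probability at least $1-\varepsilon$, either $\xi_1>z$, or $\xi_j\ge aj^{1/\gamma}$ for all $K_0\le j\le\delta n$.
\end{proposition}

\begin{proof}
Let $\eta=a^{-\gamma}/2$ and $R_0\ge\max(2,z,4/\varepsilon)$. We work on $\mathcal G(R_0)\cap\{\xi_1\le z\}$. Put $\Lambda=U_1(0)$. Since $\Lambda\ge U_1(\xi_1)$, parts (i) and (ii) of Lemma \ref{lem:one} give
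\begin{equation}\label{Lam}
\int(U-\Lambda)_+d\tau_R\le Ce_R\qquad\text{for all scales }R\ge R_0.
\end{equation}
For a scale $x\ge R_0$, Lemma \ref{lem:poisson} gives
\begin{equation}\label{NP}
N(x)\log2\le\log(x+\xi_1)+\sum_{j\ge2}\log\Big(1+\frac x{\xi_j}\Big)=\int_0^\infty(U(t)-\Lambda)P\Big(\frac tx\Big)\frac{dt}t.
\end{equation}

Let $\delta_2<\delta_1<\delta$ and $x\le\delta_2T$. By (\ref{Lam}), the part $t\le\delta T$ of the integral is at most $Cx^\gamma\sum_{x\le R\le\delta T}R^{-\gamma}e_R$. For $t>\delta T$ we use $\Lambda\ge\overline U_{\delta_1T}-Ce_{\delta_1T}$, which also follows from (\ref{Lam}). This part is then at most $x^\gamma$ times
\[
C\delta^{-\gamma}\omega(\delta_1)+o(1)+\frac1n\sum_jf_{x/T}(\lambda_j),
\]
where
\[
f_r(y)=\int_\delta^\infty\Big(\kappa(s,y)-\int\kappa(\cdot,y)\,d\tau_{\delta_1}\Big)r^{-\gamma}P\Big(\frac sr\Big)\frac{ds}s.
\]
The bracket is bounded in $L^1([\delta,+\infty),s^{-1-\gamma}ds)$, uniformly in $y$. By (\ref{PQ}), $f_r$ thus converges uniformly, as $r\to0$, to the bounded continuous function $f_0$ in which $r^{-\gamma}P(s/r)$ is replaced by $ps^{-\gamma}$. Furthermore
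\[
\lim_{\delta_1\to0}\int f_0\,d\mu_V=p\int_\delta^\infty\frac{U^{\mu_V}(s)-U^{\mu_V}(0)}{s^{1+\gamma}}ds,
\]
and the right side tends to $0$ with $\delta$, by (\ref{cV}) and $c_V=0$.

Choose $\delta$, then $\delta_1$, then $\delta_2$ small enough, and apply Lemma \ref{lem:lln} to $f_0$. Outside an event of probability $o(1)$, (\ref{NP}) and (\ref{Omega}) give, for all scales $x\in[R_0,\delta_2T]$,
\[
x^{-\gamma}N(x)\le\frac\eta2+C\sum_{x\le R\le\delta T}R^{-\gamma}\big(\log R+\log(1+N(R))\big).
\]
Suppose that $N(R)\le\eta R^\gamma$ for all scales in $(x,\delta_2T]$. Using $N(x)\le N(2x)$, and $N(R)\le n$ for $R\ge\delta_2T$, we get $\log(1+N(R))\le C\log R$ for all scales $R\ge x$ when $n$ is large. Hence $x^{-\gamma}N(x)\le\eta/2+CR_0^{-\gamma}\log R_0\le\eta$, provided $R_0$ is large. By downward induction this holds for all scales in $[R_0,\delta_2T]$. So $N(x)<2\eta x^\gamma=(x/a)^\gamma$ on that whole interval, and the proposition follows.
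\end{proof}

\section{Scaling limits at the hard edge}\label{sec:limit}

\subsection{Monotonicity}

For a weight $w\ge0$ on $(0,+\infty)$, let $\mathbf P_K[w]$ be the law on $\{0<x_1<\dots<x_K\}$ with density proportional to $\prod_{i<j}e^{b\kappa(x_i,x_j)}\prod_iw(x_i)$. Write $w\preceq w'$ if $w(s)w'(t)\ge w(t)w'(s)$ for all $s<t$. This relation is preserved by products. Let
\[
\varphi_y(t)=e^{b\kappa(t/y,1)}1_{\{t<y\}},\qquad\varphi_\infty=1.
\]

\begin{lemma}\label{lem:mono}
If $w\preceq w'$, then $\mathbf P_K[w]$ is stochastically smaller than $\mathbf P_K[w']$ in the coordinatewise order. If $y\le y'\le\infty$, then $\varphi_y\preceq\varphi_{y'}$.
\end{lemma}

\begin{proof}
The Holley--Preston inequality \cite{Pr,KR} states the following. If two probability densities on $\mathbb R^K$ satisfy $f(x\wedge y)f'(x\vee y)\ge f(x)f'(y)$ for all $x,y$, then $f$ is stochastically smaller than $f'$.

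We check this condition factor by factor. For the weights it is the relation $w\preceq w'$. For $\phi(s,t)=e^{b\kappa(s,t)}1_{\{s<t\}}$ we need
\[
\phi(s,t')\phi(s',t)\ge\phi(s,t)\phi(s',t')\qquad\text{for }s<s',\ t'<t.
\]
The right side vanishes unless $s'<t'$. In that case the inequality follows from
\[
(t'-s)(t-s')-(t-s)(t'-s')=(s'-s)(t-t')>0
\]
and the same identity for the $\theta$th powers. Since $\varphi_y$ is a multiple of $\phi(\cdot,y)$, and is nonincreasing, the second statement follows too.
\end{proof}

Our reference law is that of $K$ particles in the field of particles frozen at $j^{1/\gamma}$, $j>K$:
\[
\mathbf M_K=\mathbf P_K\Big[t^\alpha\prod_{j>K}\varphi_{j^{1/\gamma}}(t)\Big].
\]
The product converges because $m>\gamma$. By homogeneity, multiplying the frozen positions by $a$ dilates $\mathbf M_K$ by $a$. Fix $l\le K$. For $z\in(0,+\infty)^l$, let $G_K(z)=\mathbf M_K(x_i\le z_i,\ i\le l)$. We keep the notation of Section \ref{sec:meso}.

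\begin{lemma}\label{lem:comp}
Assume (\ref{Dini}), fix $K$, $a>0$ and $0<\delta<1$, and let $\mathcal F=\sigma(\xi_j:j>K)$. The following hold as $n\to\infty$, with deterministic errors which are uniform in $z$.
\begin{itemize}
\item[(i)] If $\xi_j\le aj^{1/\gamma}$ for $K<j\le\delta n$, then $\PP(\xi_i\le z_i,\ i\le l\mid\mathcal F)\ge G_K(z/a)-o(1)$.
\item[(ii)] If $\xi_j\ge aj^{1/\gamma}$ for $K<j\le\delta n$, then $\PP(\xi_i\le z_i,\ i\le l\mid\mathcal F)\le G_K(z/a)+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $\mathcal F$, the first $K$ particles have law $\mathbf P_K[t^\alpha e^{-bv}\prod_{j>K}\varphi_{\xi_j}]$. Move $\xi_j$ to $aj^{1/\gamma}$ for $K<j\le\delta n$. Move the remaining particles to $\infty$ in case (i), and to $a\lfloor\delta n\rfloor^{1/\gamma}$ in case (ii). By Lemma \ref{lem:mono}, the law increases in case (i) and decreases in case (ii).

The new weight is supported in $(0,a(K+1)^{1/\gamma})$. On this interval $v\to0$ uniformly, and the particles with $j>\delta n$ contribute a factor $1+O(n^{1-m/\gamma})$. The same estimate holds for $\prod_{j>\delta n}\varphi_{aj^{1/\gamma}}$. So the new law differs from the dilate of $\mathbf M_K$ by $o(1)$ in total variation.
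\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}}

\paragraph{Convergence in law.}
Let $c_V>0$ and $0<\varepsilon<1/2$. By Proposition \ref{prop:pos} and Lemma \ref{lem:comp}, for every $K\ge\max(K_0,l)$,
\[
G_K\Big(\frac z{1+\varepsilon}\Big)-\varepsilon-o(1)\le\PP(\xi_i\le z_i,\ i\le l)\le G_K\Big(\frac z{1-\varepsilon}\Big)+\varepsilon+o(1).
\]
In logarithmic coordinates, the L\'evy distance between $G_K$ and the law of $(\xi_1,\dots,\xi_l)$ is therefore at most $2\varepsilon+o(1)$. Fields with $c_V>0$ exist by Theorem \ref{thm:eq}(b). So $(G_K)_K$ is a Cauchy sequence in this complete metric, and the law of $(\xi_1,\dots,\xi_l)$ converges to its limit. These limits are consistent in $l$ and define $(\zeta_j)$. As $\mathbf M_K$ depends only on $\alpha,\beta,\theta$, the limit does not depend on $V$ or on $k$.

On the event of Proposition \ref{prop:pos}, for $J\ge K_0$ we have $\sum_{j>J}\xi_j^{-m}\le CJ^{1-m/\gamma}+o(1)$. Hence the convergence can be strengthened to
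\begin{equation}\label{l1}
(\xi_j^{-m})_j\to(\zeta_j^{-m})_j\quad\text{in distribution in }\ell^1,
\end{equation}
where the finite sequences are padded with zeros.

\paragraph{Part (b).}
Let $c_V=0$ and $l=1$. Proposition \ref{prop:zero} and Lemma \ref{lem:comp}(ii) give $\limsup_n\PP(\xi_1\le z)\le\varepsilon+G_K(z/a)$ for all large $K$. Letting $K\to\infty$ yields the bound $\varepsilon+\PP(\zeta_1\le z/a)$. Now let $a\to\infty$ and $\varepsilon\to0$.

\paragraph{Correlation functions.}
Let $c_V>0$, $k\ge1$ and $X>0$. Let $\PP'$ be the law of $n-k$ particles with $\alpha$ replaced by $\alpha+kb(1+\theta)$. Put
\[
\Pi(x,y)=\prod_j\Big(1-\frac x{\xi_j}\Big)\Big(1-\frac{y^\theta}{\xi_j^\theta}\Big),\qquad\Psi=\prod_j\Big(1+\frac X{\xi_j}\Big)\Big(1+\frac{X^\theta}{\xi_j^\theta}\Big).
\]
It follows directly from (\ref{model}) that the $k$-point function of the $n$ rescaled particles is
\begin{equation}\label{corr}
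\rho_{n,k}(x_1,\dots,x_k)=C_{n,k}\prod_{i<j}e^{b\kappa(x_i,x_j)}\prod_ix_i^\alpha e^{-bv(x_i)}\ \EE'\Big[\prod_i|\Pi(x_i,x_i)|^b\Big]
\end{equation}
for some constant $C_{n,k}$. Both $\Pi\in C([0,X]^2)$ and $\Psi$ are continuous functions of $(\xi_j^{-m})\in\ell^1$, and $|\Pi|\le\Psi$.

We claim that $\Psi^{kb}$ is uniformly integrable under $\PP'$ for large $n$. The tilted measure $\widetilde\PP=\Psi^{kb}\PP'/\EE'\Psi^{kb}$ equals
\[
\mathbf P_{n-k}\Big[t^\alpha e^{-bv(t)}\big((t+X)(t^\theta+X^\theta)\big)^{kb}\Big].
\]
By Lemma \ref{lem:mono}, it dominates $\mathbf P_{n-k}[t^\alpha e^{-bv}]$, under which $\Psi$ is tight by (\ref{l1}). As $\Psi$ is a decreasing function of the particles, it is tight under $\widetilde\PP$ too. Choosing $M_0$ with $\widetilde\PP(\Psi\le M_0)\ge1/2$ gives $\EE'\Psi^{kb}\le2M_0^{kb}$. Therefore
\[
\EE'\big[\Psi^{kb}1_{\{\Psi>M\}}\big]\le2M_0^{kb}\,\widetilde\PP(\Psi>M),
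\]
which proves the claim. By (\ref{l1}) for $\PP'$, the expectation in (\ref{corr}) converges uniformly on $[0,X]^k$ to a limit independent of $V$.

It remains to control $C_{n,k}$. The density of the $k$ smallest particles is (\ref{corr}) with $1_{\{\xi_1>x_k\}}$ inserted in the expectation, and the integrand is then at most $1$. Integrate over $x_1<\dots<x_k\le R$, where $R$ is a continuity point of the law of $\zeta_k$. This gives $\PP(\xi_k\le R)=C_{n,k}I_n$. By dominated convergence, $I_n$ has a positive finite limit independent of $V$. So $C_{n,k}$ converges to a limit independent of $V$, and $\rho_{n,k}(x)/\prod_ix_i^\alpha$ converges uniformly on $[0,X]^k$. In particular all moments of $N(X)$ are bounded in $n$, so the limits are the correlation functions of $(\zeta_j)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:kernel}}

Let $b=k=1$. Consider the product of the Vandermonde determinants of $(x,\lambda_1,\dots,\lambda_{n-1})$ and $(y^\theta,\lambda_1^\theta,\dots,\lambda_{n-1}^\theta)$. Write them in the bases $p_j$ and $q_j$, and integrate against $\prod_jw(\lambda_j)d\lambda_j$. By biorthogonality, the result is a constant multiple of $\sum_{j<n}p_j(x)q_j(y^\theta)$. After rescaling, this reads
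\[
\frac1TK_n\Big(\frac xT,\frac yT\Big)=C_{n,1}(xy)^{\alpha/2}e^{-(v(x)+v(y))/2}\,\EE'[\Pi(x,y)],
\]
where the constant is identified by comparing the diagonal with (\ref{corr}). By the previous subsection, the right side converges locally uniformly to a limit independent of $V$. Since $r_n=c_*^{-1/\gamma}T$, the same is true of $r_n^{-1}K_n(x/r_n,y/r_n)$. For $V(x)=x$ we have $r_n=n^{1/\gamma}$ by Section \ref{sec:lag}, and the limit is (\ref{Borodin}). \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:sharp}}

Here $\omega=V\ge0$. Let $\mu=\mu_V$ and $u=U^\mu-U^\mu(0)$. By (\ref{pos}), $u\ge0$, and $u=V$ on $\supp\mu$.

Suppose that $\int_0^\infty u(t)t^{-1-\gamma}dt<\infty$. The proof of Theorem \ref{thm:eq}(a) then gives $\mu([0,x])\sim cx^\gamma$ with $c>0$. So $[t/2,t]$ meets the support for all small $t$, and concavity on the gaps gives $u(t)\ge V(t/2)$. This contradicts the failure of (\ref{Dini}). The integral is thus infinite. By (\ref{uP}) and Fatou's lemma,
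\begin{equation}\label{blow}
\lim_{x\to0}x^{-\gamma}\int\log\Big(1+\frac xy\Big)d\mu(y)=+\infty.
\end{equation}
This is incompatible with $\mu([0,x])=O(x^\gamma)$, which proves the first statement.

Next let $V_\delta=\max(V-V(\delta),0)$. This field satisfies (\ref{Dini}) and tends to $V$ uniformly as $\delta\to0$. Since $I$ has compact sublevel sets and a unique minimizer, $\mu_{V_\delta}\to\mu$ weakly. By (\ref{cV}), (\ref{uP}), (\ref{pos}) and $P(t)\le Ct^{-\gamma}$, there is $c'>0$ depending only on $\theta$ such that
\[
c_{V_\delta}\ge c'x^{-\gamma}\int\log\Big(1+\frac xy\Big)d\mu_{V_\delta}(y)\qquad\text{for all }x>0.
\]
Lower semicontinuity and (\ref{blow}) show that $c_{V_\delta}\to\infty$. Finally, $V-V_\delta$ is nondecreasing, so by Lemma \ref{lem:mono} the particles in the field $V$ are stochastically smaller than those in the field $V_\delta$. Theorem \ref{thm:univ}(a) for $V_\delta$ gives, for $z>0$,
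\[
\limsup_{n\to\infty}\PP(n^{1/\gamma}\lambda_1\ge z)\le\PP\big(\zeta_1\ge c_{V_\delta}^{1/\gamma}z\big).
\]
The right side tends to $0$ with $\delta$. \hfill$\Box$

\begin{thebibliography}{99}\small
\bibitem{AR} Y. Ameur and J. L. Romero, The planar low temperature Coulomb gas: separation and equidistribution, \emph{Rev. Mat. Iberoam.} 39 (2023).
\bibitem{BLTW} T. Bloom, N. Levenberg, V. Totik and F. Wielonsky, Modified logarithmic potential theory and applications, \emph{Int. Math. Res. Not.} (2017); arXiv:1502.06925.
\bibitem{Bo} A. Borodin, Biorthogonal ensembles, \emph{Nuclear Phys. B} 536 (1999), 704--732.
\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau, Edge universality of beta ensembles, \emph{Comm. Math. Phys.} 332 (2014); arXiv:1306.5728.
\bibitem{Bu} R. Butez, Large deviations for biorthogonal ensembles and variational formulation for the Dykema--Haagerup distribution, \emph{Electron. Commun. Probab.} 22 (2017).
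\bibitem{BR} V. S. Buyarov and E. A. Rakhmanov, Families of equilibrium measures in an external field on the real axis, \emph{Sb. Math.} 190 (1999).
\bibitem{CR} T. Claeys and S. Romano, Biorthogonal ensembles with two-particle interactions, \emph{Nonlinearity} 27 (2014); arXiv:1312.2892.
\bibitem{FW} P. J. Forrester and D. Wang, Muttalib--Borodin ensembles in random matrix theory: realisations and correlation functions, \emph{Electron. J. Probab.} 22 (2017); arXiv:1502.07147.
\bibitem{KR} S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, \emph{J. Multivariate Anal.} 10 (1980).
\bibitem{KMc} A. B. J. Kuijlaars and K. T.-R. McLaughlin, Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{KM} A. B. J. Kuijlaars and L. D. Molag, The local universality of Muttalib--Borodin biorthogonal ensembles with parameter $\theta=\frac12$, arXiv:1810.00741.
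\bibitem{Mo} L. D. Molag, The local universality of Muttalib--Borodin ensembles when the parameter $\theta$ is the reciprocal of an integer, arXiv:2003.11299.
\bibitem{MS} L. D. Molag and M. Stevens, Universality for conditional measures of the Bessel point process, arXiv:1904.04349.
\bibitem{Mu} K. A. Muttalib, Random matrix models with additional interactions, \emph{J. Phys. A} 28 (1995).
\bibitem{Pr} C. J. Preston, A generalization of the FKG inequalities, \emph{Comm. Math. Phys.} 36 (1974).
\bibitem{RR} J. A. Ram\'irez and B. Rider, Diffusion at the random matrix hard edge, \emph{Comm. Math. Phys.} 288 (2009).
\bibitem{RW} B. Rider and P. Waters, Universality of the stochastic Bessel operator, arXiv:1610.01637.
\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.
\bibitem{Wa} D. Wang, Hard edge universality of Muttalib--Borodin ensembles with real parameter $\theta$, arXiv:2312.14840.
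\bibitem{WX} D. Wang and S.-X. Xu, Hard to soft edge transition for the Muttalib--Borodin ensembles with integer parameter $\theta$, arXiv:2501.16746.
\bibitem{WZ} D. Wang and L. Zhang, A vector Riemann--Hilbert approach to the Muttalib--Borodin ensembles, arXiv:2103.10327.
\end{thebibliography}
\end{document}
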